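\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper,margin=2.5cm]{geometry}
\numberwithin{equation}{section}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}[lemma]{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\w}{\omega}
\newcommand{\ep}{\epsilon}
\newcommand{\vep}{\varepsilon}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\sZ}{\mathsf{Z}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title{The Scaling Limit of Lattice Parafermions\\ in the Fateev--Zamolodchikov Model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
We prove that, for every $N\geq3$, the multi-point correlation functions of the discretely holomorphic parafermions of the $\Z_N$ Fateev--Zamolodchikov model on a cylinder converge to those of the $\Z_N$-parafermionic conformal field theory. The normalisation is determined exactly: the two-point amplitude is $N^{1-2/N}/\Gamma(1/N)^2$. The missing half of the Cauchy--Riemann equations is obtained from the analyticity of the transfer matrix in the spectral parameter. The limit is then identified by showing that the ground state of the lattice model saturates a unitarity bound for current algebras.
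\end{abstract}

\section{Introduction}

The Fateev--Zamolodchikov (FZ) model \cite{FZ82} is a self-dual $\Z_N$ spin model whose weights solve the star-triangle equations. It contains the critical Ising and three-state Potts models as the cases $N=2,3$, and it is the critical point of the integrable chiral Potts model \cite{BPA}. Since 1985 its scaling limit has been expected to be the $\Z_N$-parafermionic conformal field theory (CFT) of \cite{ZF85}, whose chiral algebra is generated by two holomorphic fields $\psi^\pm$ of spin $s=1-1/N$.

Lattice parafermions are products of neighbouring order and disorder variables \cite{FK}. Rajabpour and Cardy \cite{RC} found that at the FZ point their contour sums around plaquettes vanish. Ikhlef and Weston \cite{IW} derived this relation from the conserved quantum group currents of \cite{BF}, and extended it to the chiral regime. However, for $N\geq3$ the relation supplies only one equation for every two unknowns. As emphasised in \cite{RC}, it therefore does not show that the parafermions have a holomorphic scaling limit, let alone identify the limit.

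For $N=2$ the equations are complete and convergence is known \cite{Smi,CS}. For $N=3$, lattice operators were matched with CFT fields by symmetry arguments and simulations in \cite{Mong}. There has recently been great progress on the six-vertex model and the associated random-cluster models \cite{DKLM,A1,A2}, in which the spectral theory of the transfer matrix plays an important part. To our knowledge, no representation by such models is available for the FZ model with $N\geq5$.

In this paper we prove that the correlation functions of any number of lattice parafermions, placed at distinct heights on an infinite cylinder, converge to the correlation functions of \cite{ZF85}. The result holds for all $N\geq3$ and all values of the anisotropy. The proof has three steps.
\begin{itemize}
\item[(i)] We continue the discrete Cauchy--Riemann relation to complex spectral parameters. Cauchy's formula in the spectral parameter then gives sharp bounds on the parafermion between states of low energy, and supplies the missing equations up to a negligible error.
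\item[(ii)] Every subsequential limit, multiplied by a free boson exponential, is a system of currents of dimension one. We show that the two-point amplitude $A$ of the limit satisfies $A\geq A_N$ for an explicit $A_N$, and that equality forces the currents to generate $\widehat{\mathfrak{sl}}_2$ at level $N$.
\item[(iii)] We prove $A\leq A_N$ from the functional relations of the chiral Potts model \cite{BS,BBP}. The analyticity properties which are usually assumed in such calculations are proved here.
\end{itemize}

Section~\ref{sec:model} introduces the model and states the theorem. Step (i) is carried out in Section~\ref{sec:low}, step (iii) in Section~\ref{sec:gs}, and step (ii) in Sections~\ref{sec:limit} and~\ref{sec:ident}. We conclude in Section~\ref{sec:conc}.

\section{The Fateev--Zamolodchikov Model}\label{sec:model}

\subsection{Definitions}

Fix $N\geq3$ and put $q=e^{i\pi/N}$, $\w=q^2$, $s=1-1/N$. For a spectral parameter $u$ we write $\lambda=e^{iu/N}$ and $\zeta=e^{iu}$. The FZ weight is the even function on $\Z_N$ with $w_u(0)=1$ and
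\begin{equation}\label{eq:w}
\frac{w_u(k+1)}{w_u(k)}=\frac{\sin(\pi k/N+u/2N)}{\sin(\pi(k+1)/N-u/2N)}=q\,\frac{1-\lambda\w^k}{\lambda-\w^{k+1}}\,.
\end{equation}
It is positive for $0<u<2\pi$, and bounded and analytic for $|\Re u|\leq3\pi/2$. We have $w_0(k)=\delta_{k,0}$, $w_\pi=1$ and, with $\rho(u)=\sum_kw_u(k)$,
\begin{equation}\label{eq:four}
w_{\pi-u}w_{\pi+u}=1,\qquad\sum_kw_u(k)\w^{kl}=\rho(u)w_{\pi-u}(l),\qquad\rho(u)\rho(-u)=N\frac{\tan(u/2N)}{\tan(u/2)}\,.
\end{equation}

Fix an angle $0<\theta<\pi$. The spins live at the points $2j+y(e^{i\theta}-1)$, $(j,y)\in\Z^2$. The site $(j,y)$ is joined to $(j,y+1)$ with weight $w_\theta$ and to $(j+1,y+1)$ with weight $w_{\pi-\theta}$. This is the usual rhombic embedding, and $\theta=\pi/2$ is the isotropic square lattice. We identify $j$ with $j+M$ and set $\delta=\pi/M$, so that the cylinder has circumference $2\pi$ after rescaling by $\delta$. Constants $C,c>0$ never depend on $M$.

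\subsection{Transfer matrix and $\Z_N$ charges}

A row configuration is a sequence $a=(a_j)_{j\in\Z}$ in $\Z_N$ with $a_{j+M}=a_j+\bar m$ for some twist $\bar m\in\Z_N$. These sequences form an orthonormal basis of the state space. The transfer matrix preserves $\bar m$ and has entries
\begin{equation}
T(u)_{b,a}=\kappa(u)^{-M}\prod_{j=1}^Mw_u(b_j-a_j)\,w_{\pi-u}(b_{j+1}-a_j).
\end{equation}
Here $\log\kappa$ is the analytic function on $0\leq\Re u\leq\pi$ which is real for real $u$, and whose real part is bounded and equals $\frac12\log\rho(iy)\rho(-iy)$ at $u=iy$ and $u=\pi+iy$. By reflection, $\kappa$ extends to $-\pi<\Re u<2\pi$, with $\kappa(\pi-u)=\kappa(u)$ and $\kappa(u)\kappa(-u)=\rho(u)\rho(-u)$.

The matrices $T(u)$ commute, by the star-triangle equations \cite{FZ82}. Moreover $T(0)=1$, the matrix $S=T(\pi)$ is the translation by one spin, and crossing symmetry reads
\begin{equation}\label{eq:cross}
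T(u)^*=T(\pi-\bar u)S^{-1}.
\end{equation}
Hence there is a common orthonormal eigenbasis, with eigenvalues $\Lambda_a(u)$. Let $\Omega$, with eigenvalue $\Lambda_0$, be the normalised Perron--Frobenius vector at $\bar m=0$. By \eqref{eq:four}, the entries of $T(\theta)$ in the Fourier basis are sums of positive terms when $\bar m=0$, and a twist only multiplies these terms by phases. Thus $|\Lambda_a(\theta)|\leq\Lambda_0(\theta)$ for all $a$.

Let $\mathsf R$ raise all spins by one. We call \emph{sector $k$} the subspace where $\bar m=k$ and $\mathsf R=\w^{-k}$. In this sector $S^M=\mathsf R^{-k}=\w^{k^2}$.

\subsection{Lattice parafermions}

The spin operator is $\sigma_j=\w^{a_j}$. The disorder operator $\mu_j$ sends $a_l$ to $a_l+\lceil(l-j)/M\rceil$ for all $l$. Put
\begin{equation}
\chi_{2j}=\mu_j\sigma_j,\qquad\chi_{2j+1}=-q\,\mu_j\sigma_{j+1},\qquad\psi_j=\chi_{2j}+\chi_{2j+1}=S^j\psi_0S^{-j}.
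\end{equation}
The $\chi_l$ are unitary and map sector $k$ to sector $k+1$. They satisfy
\begin{equation}\label{eq:para}
\chi_l^N=1,\qquad\chi_{l'}\chi_l=\w\chi_l\chi_{l'}\quad(l<l'<l+2M),
\end{equation}
and $\chi_{l+2M}=\w\chi_l$ on sector $0$. Charge conjugation $a\mapsto-a$ commutes with $T(u)$ and exchanges $\psi_j$ with $\psi_j^*$.

Writing $T=T(u)$, define $X_j=X_j(u)=\mu_j(\lambda T\sigma_j-\sigma_jT)$. Then $X_j(0)=0$ and $X_j(\pi)=-\psi_jS$. The discrete Cauchy--Riemann relations of \cite{RC,IW} take the form
\begin{align}
X_j&=q^{-1}(T\sigma_j-\lambda\sigma_jT)\mu_{j-1},\label{eq:CR1}\\
\psi_jT-T\psi_j&=X_{j+1}-X_j.\label{eq:CR2}
\end{align}
To check them, put $k=b_{j+1}-a_j$, $l=b_{j+1}-a_{j+1}$, $w=w_u$ and $\bar w=w_{\pi-u}$. Up to a common factor, the $(b,a)$ entries of $\mu_jT$, $T\mu_j$ and $\mu_{j+1}T$ are $\bar w(k-1)w(l-1)$, $\bar w(k)w(l-1)$ and $\bar w(k)w(l)$. Then \eqref{eq:CR1} at $j+1$ is the recursion \eqref{eq:w} for $w$. Given this, \eqref{eq:CR2} is the recursion for $\bar w$.

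For an edge $e$ from $(j,y)$ to $(j,y+1)$, respectively to $(j+1,y+1)$, we set
\begin{equation}
\psi^+(e)=\frac{X_j(\theta)}{e^{i\theta}-1}\,,\qquad\text{respectively}\qquad\psi^+(e)=\frac{X_j(\theta)+\psi_jT(\theta)}{e^{i\theta}+1}\,.
\end{equation}
This is the contour sum of the parafermion $e^{-is\alpha}\sigma\mu$ of \cite{RC,IW} along two sides of the rhombus containing $e$, divided by the displacement along $e$. Let $\psi^-(e)$ be its charge conjugate, and put $z(e)=\delta\,(2j+y(e^{i\theta}-1))$. We keep $j\in\Z$, since the lift records the position of the disorder tail. For edges starting in rows $y_1>\dots>y_p$ and signs $\ep_i$, the correlation function on the infinite cylinder is
\begin{equation}
\Big\langle\prod_{i=1}^p\psi^{\ep_i}(e_i)\Big\rangle=\frac{\aver{\Omega,\psi^{\ep_1}(e_1)T(\theta)^{y_1-y_2-1}\psi^{\ep_2}(e_2)\cdots\psi^{\ep_p}(e_p)\Omega}}{\Lambda_0(\theta)^{y_1-y_p+1}}\,.
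\end{equation}
It vanishes unless $\sum\ep_i\in N\Z$.

\subsection{The parafermionic CFT and the main result}

We recall the correlation functions of \cite{ZF85}. Take the irreducible vacuum module of $\widehat{\mathfrak{sl}}_2$ at level $N$, with vacuum $v_0$, currents $J^\pm(Z)=\sum J^\pm_nZ^{-n-1}$, and non-zero commutators
\[
[J^0_m,J^0_n]=2Nm\delta_{m+n,0},\quad[J^0_m,J^\pm_n]=\pm2J^\pm_{m+n},\quad[J^+_m,J^-_n]=J^0_{m+n}+Nm\delta_{m+n,0}.
\]
For $\ell\geq1$, let $v_{\pm\ell}$ be the unit vector which is a positive multiple of $(J^\pm_{1-2\ell})^Nv_{\pm(\ell-1)}$. For $\Im z_1>\dots>\Im z_p$, $Z_i=e^{-iz_i}$ and $\sum\ep_i=\ell N$, put
\begin{equation}\label{eq:ZF}
G^{\rm CFT}_\ep(z)=N^{-p/2}\prod_iZ_i^s\prod_{i<j}(Z_i-Z_j)^{-2\ep_i\ep_j/N}\,\aver{v_\ell,J^{\ep_1}(Z_1)\cdots J^{\ep_p}(Z_p)v_0}.
\end{equation}
The branches are $Z_i^\alpha=e^{-i\alpha z_i}$ and $(Z_i-Z_j)^\alpha=Z_i^\alpha(1-Z_j/Z_i)^\alpha$.

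\begin{theorem}
Let $N\geq3$, $0<\theta<\pi$ and $\sum\ep_i\in N\Z$. Let $M\to\infty$, and suppose that $z(e_i)\to z_i$ with $\Im z_1>\dots>\Im z_p$. Then
\[
\delta^{-ps}\Big\langle\prod_{i=1}^p\psi^{\ep_i}(e_i)\Big\rangle\longrightarrow A_N^{p/2}\,G^{\rm CFT}_\ep(z_1,\dots,z_p),\qquad A_N=\frac{N^{1-2/N}}{\Gamma(1/N)^2}\,.
\]
\end{theorem}

For example, with $d(z)=-2i\sin(z/2)$, the limits for $\ep=(+,-)$ and for $N$ equal signs are
\[
A_N\,d(z_1-z_2)^{-2s}\qquad\text{and}\qquad\frac{(N-1)!}{\Gamma(1/N)^N}\prod_{i<j}d(z_i-z_j)^{-2/N}.
\]

\section{Parafermions at Low Energy}\label{sec:low}

We use square brackets for functions of $\zeta$, as in $\Lambda_a[\zeta]=\Lambda_a(u)$, and we set
\[
\vartheta(\zeta)=\frac{1-\zeta}{1+\zeta}\,,\qquad r(\zeta)=\max(|\zeta|,|\zeta|^{-1}),\qquad\mathcal D_R=\{\Im\zeta\geq0,\ r(\zeta)\leq R\}.
\]

\subsection{The inversion relation}

The first lemma is an operator form of the inversion relation \cite{Str}. The triangular structure used in its proof comes from \cite{BBP}.

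\begin{lemma}\label{lem:inv}
For $0\leq\Re u\leq\pi$ we have $\|T(u)\|\leq N$. For $|\Re u|\leq\pi/2$,
\begin{equation}\label{eq:inv}
\|T(u)T(u+\pi)-S\|+\big\|[\mu_0,T(u)\sigma_0T(u+\pi)S^{-1}]\big\|\leq C|\vartheta(\zeta)|^{M-1}.
\end{equation}
\end{lemma}

\begin{proof}
For imaginary $u$, \eqref{eq:four} shows that $|w_{\pi-u}|=1$ and that convolution with $w_u/\kappa(u)$ is unitary. Replacing $a_M,a_{M-1},\dots,a_1$ one after another by $b_M,\dots,b_1$ writes $T(u)$, restricted to a fixed value of $a_M$, as a product of unitaries. So $\|T(u)\|\leq N$ for $\Re u=0$. By \eqref{eq:cross} the same holds for $\Re u=\pi$, and the Phragm\'en--Lindel\"of principle gives the first claim.

The $(b,b')$ entry of $T(u)T(u+\pi)S^{-1}$ is $\prod_{j=0}^{M-1}U_j$, where
\[
U_j=\frac1{\rho(u)\rho(-u)}\sum_{a\in\Z_N}w_u(b_j-a)\,w_{-u}(b'_j-a)\,w_{\pi-u}(b_{j+1}-a)\,w_{\pi+u}(b'_{j+1}-a).
\]
Inserting $\sigma_0$ puts a factor $\w^a$ into $U_0$. Let $k_j=b'_j-b_j$. If $k_{j+1}=0$, the last two weights cancel and $U_j=\delta_{k_j,0}$. Hence the entries with $k_1=0$ form the identity matrix when there is no insertion. With the insertion they form an operator commuting with $\mu_0$, because the modified $U_0$ then does not depend on $b_1=b_1'$.

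It remains to bound the entries with $k_1\neq0$. The factor $U_0$ is bounded, with or without insertion. So we fix $\bar m$, $b_1\neq b'_1$, $b_M$ and $b'_M$, and consider the matrix $V(u)$ with entries $\prod_{j=1}^{M-1}U_j$ on the other spins. Its non-zero entries have all $k_j\neq0$, so $V$ vanishes to order $M-1$ at $u=0$. Since $|\vartheta|=1$ for $\Re u=\pm\pi/2$, it suffices to prove $\|V\|\leq C$ on these two lines. Since $V(-u)$ is the transpose of $V(u)$, we may take $\Re u=-\pi/2$.

On functions of three spins $(x_1,x_2,x_3)$, let $R_1(u)$ and $R_3(u)$ multiply by $w_{\pi-u}(x_1-x_2)$ and $w_{\pi-u}(x_2-x_3)$, and let $R_2(u)$ be convolution with $w_u/\rho(u)$ in $x_2$. Then $R_i(u)R_i(-u)=1$ and $R_i(u)^*=R_i(\bar u)$. The star-triangle equations read
\[
R_i(u)R_{i'}(u+u')R_i(u')=R_{i'}(u')R_i(u+u')R_{i'}(u),\qquad|i-i'|=1.
\]
There is no scalar factor, as one sees by taking determinants and using continuity. The operator $F(u_1,u_2)=R_2(u_2)R_3(u_2)R_1(u_1)R_2(u_1)$ therefore satisfies
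\[
F(u_2,u_1)R_3(u_2-u_1)=R_1(u_2-u_1)F(u_1,u_2).
\]
Take the residue at $u_1=u+\pi$, $u_2=u$. The residue of $w_{u'}(k)$ at $u'=2\pi$ is proportional to $\mathsf s(k)=|\sin(\pi k/N)|$. On our line $F(u_2,u_1)^{-1}=F(u_1,u_2)^*$. Hence $F=F(u+\pi,u)$ obeys
\[
F^*\,\mathsf s(x_1-x_2)\,F=\mathsf s(x_2-x_3).
\]
The entry of $F$ from $(b'_j,b'_{j+1},b_{j+1})$ to $(b'_j,b_j,b_{j+1})$ is $U_j\,\rho(-u)/\rho(u+\pi)$, and the last ratio has modulus one. So $V$ is, up to a phase, a block of the product $\mathsf F$ of these gates for $j=M-1,\dots,1$. Iterating the identity gives $\mathsf F^*\mathsf s(k_1)\mathsf F=\mathsf s(k_M)\leq1$, and so $\|V\|^2\leq1/\sin(\pi/N)$.
\end{proof}

\subsection{Eigenvalues}

Define the energy $E_a=-\log|\Lambda_a(\theta)|/\sin\theta$, and let $\Pi_E$ project onto the states with $E_a\leq E$. We call $E$ \emph{admissible} if $h_0\delta\leq E\leq E_*$, where $h_0$ is a large constant and $E_*$ a small one.

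\begin{lemma}\label{lem:eig}
All $E_a\geq-C\delta$. There is $\eta>0$ such that, for admissible $E$, $R=\eta/E$ and $E_a\leq E$,
\[
|\Lambda_a[\zeta]-1|\leq CE\,r(\zeta)\leq\tfrac1{10}\qquad(\zeta\in\mathcal D_R).
\]
\end{lemma}

\begin{proof}
Write $\Lambda=\Lambda_a$. By \eqref{eq:cross} and \eqref{eq:inv},
\begin{equation}\label{eq:refl}
\Lambda[\zeta]\,\overline{\Lambda[\bar\zeta]}=1+O(e^{-cM/r(\zeta)})\qquad(|\arg\zeta|\leq\pi/4),
\end{equation}
and symmetrically around the negative axis. The harmonic function
\[
b(\zeta)=C\,\Re\Big(\frac{\delta\zeta}{\delta\zeta+i}+\frac{i\delta}{\zeta+i\delta}\Big)=O(\delta\,r(\zeta))
\]
is comparable to $C\min(1,\delta^2r(\zeta)^2)$ on the real axis. For large $C$ it dominates $\log|\Lambda|$ there, and also $-\log|\Lambda|$ wherever the error in \eqref{eq:refl} is at most $1/2$. Thus $g=b-\log|\Lambda|$ is a non-negative superharmonic function in the upper half-plane. This gives $E_a\geq-C\delta$.

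The function $g$ is the sum of the Green functions of the zeros of $\Lambda$ and the Poisson integral of a positive measure on $\mathbb R\cup\{\infty\}$. If $E_a\leq E$, then $g(e^{i\theta})\leq CE$. A zero $\zeta_0$ with $\pi/4\leq\arg\zeta_0\leq3\pi/4$ contributes at least $c/r(\zeta_0)$ to this value. Together with \eqref{eq:refl}, this shows that $\Lambda$ has no zeros in $\mathcal D_{R_0}$, where $R_0=c/E$.

The part of the measure with $r\leq R_0$ contributes at most $2b$ to $g$. For any source outside $\mathcal D_{R_0}$, the Green or Poisson kernel at $\zeta\in\mathcal D_{R_0/2}$ is at most $Cr(\zeta)$ times the kernel at $e^{i\theta}$. Hence $|\log|\Lambda||\leq CEr$ in $\mathcal D_{R_0/2}$. By \eqref{eq:refl} this bound extends by an angle $\pi/4$ beyond the real axis. The gradient estimate for harmonic functions gives $|\zeta\,\partial_\zeta\log\Lambda|\leq CEr$ in $\mathcal D_{R_0/4}$. Now integrate from $\Lambda[1]=1$ and choose $\eta$ small.
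\end{proof}

\subsection{The missing Cauchy--Riemann equations}

Part (a) below says that at low energy $\psi^+(e)$ does not depend on the direction of $e$, up to an error $O(E)$ which is small compared with $E^s$.

\begin{prop}\label{prop:CR}
Let $E$ be admissible and $R=\eta/E$.
\begin{itemize}
\item[(a)] $\|\Pi_E\psi_j\Pi_E\|\leq CE^s$ and $\big\|\Pi_E\big(X_j(\theta)-\frac12(e^{i\theta}-1)\psi_j\big)\Pi_E\big\|\leq CE$.
\item[(b)] If $E_a\leq E$, then $\log\Lambda_a(\theta)=-E_a\sin\theta+\frac12(1-\cos\theta)\log\Lambda_a(\pi)+O(E^2)$.
\item[(c)] If $E/2<E_a\leq E$, the angular mean of $|\Lambda_a-1|^2$ over the two semicircles of $\partial\mathcal D_R$ is at least $c$.
\end{itemize}
\end{prop}

\begin{proof}
Compress all operators by $\Pi_E$. For $\zeta\in\mathcal D_R$ define
\[
\mathbb T[\zeta]=\begin{pmatrix}T&X_0\\0&T\end{pmatrix},\qquad\mathbb H[\zeta]=\log\mathbb T[\zeta]=\begin{pmatrix}H&D\\0&H\end{pmatrix}.
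\]
The logarithmic series converges by Lemma~\ref{lem:eig}. We say that such a triangular matrix has \emph{size} $\vep$ at $\zeta$ if its diagonal is $O(\vep)$ and its corner is $O(\vep(1+|\zeta|^{1/N}))$. By Lemma~\ref{lem:inv}, $\mathbb T$ and $\mathbb H$ have size $1$.

Let $\zeta=x>0$ and $T_+=T(u+\pi)$. Using \eqref{eq:CR1} for $X_0(u+\pi)$, the corner of $\mathbb T[x]\mathbb T[-x]$ is
\[
q^{-1}TT_+\sigma_0\mu_{-1}-\mu_0\sigma_0TT_++\lambda[\mu_0,T\sigma_0T_+S^{-1}]S.
\]
With $S$ in place of $TT_+$, the first two terms give $X_0(\pi)$. So by \eqref{eq:inv}, $\mathbb T[x]\mathbb T[-x]-\mathbb T[-1]$ has size $|\vartheta(x)|^{M-1}$. Relation \eqref{eq:CR2} says that $\mathbb T[x]$ commutes with $\mathbb T[-1]$. After rescaling the corners by a diagonal conjugation, all three matrices are within $1/5$ of the identity, where the logarithm is Lipschitz. Hence $\mathbb H[x]+\mathbb H[-x]-\mathbb H[-1]$ has size
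\begin{equation}\label{eq:jump}
|\vartheta(x)|^{M-1}\leq Ch_0^{-4}\,|\vartheta(x)|^2\,(r(x)/R)^4.
\end{equation}

Extend $\mathbb H$ to the lower half of the annulus $r(\zeta)\leq R$ by $\mathbb H[\zeta]=\mathbb H[-1]-\mathbb H[-\zeta]$. Since $\mathbb H[1]=0$, Cauchy's formula gives, for $|\zeta|=1$,
\begin{equation}\label{eq:cauchy}
\mathbb H[\zeta]=\frac{\zeta-1}{2\pi i}\int\frac{\mathbb J(x)\,dx}{(x-\zeta)(x-1)}\,.
\end{equation}
The integral runs over the two boundary circles, where $\mathbb J=\mathbb H$, and the two real segments, where $\mathbb J$ is the jump bounded in \eqref{eq:jump}. Substitute
\[
\frac1{x-\zeta}=\frac1x+\frac\zeta{x(x-\zeta)}\quad(|x|>1),\qquad\frac1{x-\zeta}=-\frac1\zeta+\frac x{\zeta(x-\zeta)}\quad(|x|<1).
\]
We obtain
\begin{align*}
H[\zeta]&=(\zeta-1)H_++(\zeta^{-1}-1)H_-+O(R^{-2}),\\
D[\zeta]&=(\zeta-1)D_++(\zeta^{-1}-1)D_-+O(R^{-2+1/N}),
\end{align*}
where $H_\pm$ and $D_-$ are $O(R^{-1})$, and $D_+=O(R^{-1+1/N})$.

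On the unit circle $T=1+O(E)$, so $X_0=D+O(E)$. Comparing $\zeta=e^{i\theta}$ with $\zeta=-1$ gives (a) for $j=0$, and conjugation by $S$ gives all $j$. Next, the expansion of $H$ reads $H(u)=\frac12(1-\cos u)H(\pi)+i(H_+-H_-)\sin u+O(E^2)$. By \eqref{eq:cross}, the eigenvalues of $i(H_+-H_-)$ are real up to $O(E^2)$, which gives (b). Finally, if $E_a>E/2$, then \eqref{eq:cauchy} gives
\[
cE\leq|\log\Lambda_a(\theta)|\leq\frac CR\big(\operatorname{mean}|\Lambda_a-1|+E+h_0^{-4}\big).
\]
Since $RE=\eta$, this proves (c) when $E_*$ and $1/h_0$ are small enough.
\end{proof}

\subsection{Powers of the charges}

For a half-open interval $I\subset\mathbb R$ of length at most $2\pi$, define the charge
\[
Q^+_I=\delta^{1/N}\sum_{2\delta j\in I}\psi_j,\qquad Q_I^-=(Q_I^+)^*.
\]

\begin{lemma}\label{lem:mom}
For $h\geq h_0$ we have $\|Q^\pm_I\Pi_{h\delta}\|\leq Ch^s$. For fixed $k$ and $h$, the norms $\|(Q_I^\pm)^k\Pi_{h\delta}\|$ are bounded, and
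\[
\lim_{h'\to\infty}\limsup_{M\to\infty}\|(1-\Pi_{h'\delta})(Q^\pm_I)^k\Pi_{h\delta}\|=0.
\]
These statements are uniform in $I$.
\end{lemma}

\begin{proof}
By charge conjugation, consider $Q=Q_I^+$, a sum over $j_1\leq j<j_2$. By \eqref{eq:CR2}, $QT-TQ=\delta^{1/N}(X_{j_2}-X_{j_1})$. Let $\alpha,\beta$ denote monomials in $\sigma_{j_1},\mu_{j_1},\sigma_{j_2},\mu_{j_2}$. The operator $Q-\delta^{1/N}\chi_{2j_1}$ commutes with every such monomial up to a phase, and $\chi_{2j_1}$ is itself a monomial. So $Q\alpha T\beta$ equals a phase times $\alpha T\beta Q$, plus a bounded number of terms $\alpha'T\beta'$ with coefficients $O((\delta r(\zeta))^{1/N})$. By induction,
\[
Q^kT[\zeta]-T[\zeta]Q^k=\sum_{i<k}B_iQ^i,\qquad\|B_i\|\leq C(\delta r(\zeta))^{(k-i)/N}.
\]

Put $\Pi=\Pi_{h\delta}$ and $m_k=\|Q^k\Pi\|$. Let $E\geq h\delta$ be admissible. On the semicircles $r(\zeta)=\eta/E$ we have $\|(T-1)\Pi\|\leq Ch\delta/E$ by Lemma~\ref{lem:eig}, and so
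\[
\|(T-1)Q^k\Pi\|\leq C\frac{h\delta}E\,m_k+C\Big(\frac\delta E\Big)^{1/N}\sum_{i<k}m_i.
\]
Apply the operator on the left to a vector, and average the squared norm over $\zeta$. By Proposition~\ref{prop:CR}(c), the same bound then holds for $\|(\Pi_E-\Pi_{E/2})Q^k\Pi\|$. For the states with $E_a>E_*/2$ we use $\zeta=e^{i\theta}$, where $|\Lambda_a-1|\geq c$. Summing over dyadic $E$ gives, for $h\leq h'\leq E_*/\delta$,
\begin{equation}\label{eq:tail}
\|(1-\Pi_{h'\delta})Q^k\Pi\|\leq C\frac h{h'}\,m_k+Ch'^{-1/N}\sum_{i<k}m_i.
\end{equation}
Taking $h'=2Ch$ yields $m_k\leq2\|\Pi_{h'\delta}Q^k\Pi\|+C\sum_{i<k}m_i$.

For $k=1$, Proposition~\ref{prop:CR}(a) now gives $m_1\leq Ch^s$. If $h'>E_*/\delta$, this bound follows instead from $\|Q\|\leq C\delta^{-s}$. For $k>1$ use $\|\Pi_{h'\delta}Q^k\Pi\|\leq\|Q^*\Pi_{h'\delta}\|\,m_{k-1}$ and induction. The last claim then follows from \eqref{eq:tail}.
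\end{proof}

\section{The Ground State}\label{sec:gs}

In this section $Q=Q^+_{[0,2\pi)}$, and
\[
B_N=\frac{2\pi^2\,\Gamma(s)}{\Gamma(2s)\Gamma(1/N)}\,.
\]

\begin{prop}\label{prop:gs}
We have $\Lambda_0(\theta)\geq1$. The vector $\Omega$ is an eigenvector of $Q^*Q+QQ^*$, and
\[
\limsup_{M\to\infty}\|Q\Omega\|^2\leq A_NB_N.
\]
\end{prop}

We use a $T$-system as in \cite{KP}, a $Y$-system of type $D_N$ as in \cite{FZ91}, and a comparison with an ordinary differential equation in the spirit of \cite{DT}.

\subsection{Functional relations}

We work at $\bar m=0$, and let $\sZ_j$ lower the spin $a_j$. For $0\leq v\leq\pi/2$ put $\nu=e^{-iv/N}$ and
\[
\boldsymbol\tau(t)=\operatorname{tr}L_1\cdots L_M,\qquad L_j=\begin{pmatrix}1+t\sZ_j&\sqrt t\,(\nu-q\nu^{-1}\sZ_j)\sigma_j^{-1}\\\sqrt t\,\sigma_j(\nu^{-1}-q\nu\sZ_j)&t+\sZ_j\end{pmatrix}.
\]
Let $\mathsf W_u$ be the matrix with entries $\prod_jw_u(b_j-a_j)w_u(b_{j+1}-a_j)$, and set
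\[
\Delta(t)=[(1+\nu^2t)(1+\nu^{-2}t)]^M,\qquad\alpha_\pm(t)=[(1\pm e^{iv}t^{N/2})(1\pm e^{-iv}t^{N/2})]^M.
\]
We quote three finite-size identities from \cite{BBP}.\footnote{See (3.46) and (4.27) there, restated as (8)--(18) in \cite{Bax03}; the weights of $\tau_2$ are (14)--(15) in \cite{Bax04}. We take the limit $k'=1$, with vertical rapidities $(x,y,\mu)=(\nu^{\mp1},q\nu^{\mp1},1)$ and horizontal rapidity $(\lambda,q\lambda,1)$, and apply charge conjugation. Our $\tau_j(t)$ and $\Delta(t)$ are $\tau_j(-q^{2-j}t)$ and $z(-qt)$ there.}
\begin{itemize}
\item[(F1)] $\boldsymbol\tau(t)$ commutes with the positive matrix $\mathsf W_{\pi/2+v}\mathsf W_{\pi/2-v}^{\,t}$. We write $\tau_2(t)$ for its eigenvalue on the Perron--Frobenius vector $\Omega_v$ of this matrix. Note that $\Omega_0=\Omega$.
\item[(F2)] Let $\tau_1=1$ and $\tau_{j+1}(t)=\tau_j(t/q)\tau_2(q^{j-1}t)-\Delta(q^{j-2}t)\tau_{j-1}(t/q^2)$ for $j\geq2$. Then
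\[
\tau_{N+1}(t)=\Delta(-t)\tau_{N-1}(t)+\alpha_+(t)+\alpha_-(t).
\]
\item[(F3)] For $v=0$ and $t=\lambda^2$, we have $\Lambda_0(u)\Lambda_0(u+\pi)=1+\Delta(-t)\tau_{N-1}(t)/\alpha_+(t)$.
\end{itemize}
The $\tau_j$ are tridiagonal determinants, so Jacobi's identity gives
\begin{equation}\label{eq:T}
\tau_j(qt)\tau_j(t/q)=\phi_j(t)+\tau_{j-1}(t)\tau_{j+1}(t),\qquad\phi_j(t)=\prod_{i=1}^{j-1}\Delta(q^{2i-j}t).
\end{equation}

\begin{lemma}\label{lem:zero}
For $2\leq j\leq N$, the polynomial $\tau_j$ has no zeros in the sector $|\arg t|\leq\pi/N$.
\end{lemma}

\begin{proof}
For $t>0$, complex conjugation transposes the $2\times2$ matrix $L_j$, and so acts on $\boldsymbol\tau$ as a reflection of the row. The vector $\Omega_v$ is real, and invariant under reflection and under $\prod\sZ_j$. Hence $\tau_2$ has real coefficients and degree $M$, with constant and leading coefficients $2$. It follows that $\tau_j$ has real coefficients and degree $(j-1)M$, with constant and leading coefficients $j$. Its zeros thus move continuously in $\mathbb C\setminus\{0\}$ as $v$ varies, and the set of $v$ for which the lemma holds is open.

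This set is also closed. At a limit point there are no zeros in the open sector, so $\tau_2,\dots,\tau_N$ are positive for $t>0$. So is $\tau_{N+1}$, by (F2). Since $\phi_j(t)\geq0$, \eqref{eq:T} gives $|\tau_j(q^{\pm1}t)|^2>0$, and there are no zeros on the boundary either.

At $v=\pi/2$, the vector $\Omega_v$ is constant and is annihilated by the off-diagonal entries of $L_j$. So $\tau_2=2(1+t)^M$, and $\tau_j=j\prod_{i=1}^{j-1}(1+q^{2i-j}t)^M$, whose zeros have $|\arg t|\geq2\pi/N$. The set is therefore the whole interval.
\end{proof}

\subsection{The $Y$-system}

From now on $v=0$ and $\zeta=t^{N/2}$. Define
\[
Y_j=\frac{\tau_j\tau_{j+2}}{\phi_{j+1}}\quad(1\leq j\leq N-2),\qquad Y_\pm=\Big(\frac{1-t}{1\mp\zeta}\Big)^{2M}\tau_{N-1}.
\]
We regard the labels as the nodes of the Dynkin diagram $D_N$, with $\pm$ attached to $N-2$. Then \eqref{eq:T} and (F2) give
\begin{equation}\label{eq:Y}
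Y_a(qt)Y_a(t/q)=\prod_{b\sim a}(1+Y_b(t)),\qquad Y_-=\vartheta(\zeta)^{2M}Y_+.
\end{equation}
By Lemma~\ref{lem:zero}, for $a\neq-$ the functions $Y_a$ and $1/Y_a$ are analytic and bounded in $\Re\zeta\geq0$, and positive for $\zeta>0$. Poisson's formula gives
\begin{equation}\label{eq:TBA}
\log Y_a=\sum_{b\sim a}\mathcal K\log(1+Y_b)\quad(a\neq-),\qquad(\mathcal Kf)(\zeta)=\frac1\pi\int_0^\infty\frac{\zeta f(x)\,dx}{\zeta^2+x^2}\,.
\end{equation}

Suppose that $\Lambda_0(u)=0$ with $0<\Re u<\pi$. By (F3), $Y_-=-1$ at both $u$ and $u-\pi$. Then \eqref{eq:Y} forces $Y_{N-2}=0$ at $u-\pi/2$, which contradicts Lemma~\ref{lem:zero}. On the boundary of the strip $|\Lambda_0|\geq1$, by (F3) and \eqref{eq:cross}, and $|\Lambda_0|\to\sqrt N$ as $\Im u\to\pm\infty$. The minimum principle gives $\Lambda_0(\theta)\geq1$.

Next we compute the coefficient of $t$ in $\boldsymbol\tau(t)$. With $g_{2j-1}=\sZ_j$ and $g_{2j}=\sigma_j^{-1}\sigma_{j+1}$ we have $\chi_{l+1}=-q\chi_lg_l$. Expanding the trace, the coefficient is
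\[
\sum_{l=0}^{2M-1}\ \sum_{l<l'<l+2M}(-q)^{l'-l-1}g_l\cdots g_{l'-1}=-q^{-1}\sum_{l=0}^{2M-1}\ \sum_{l<l'<l+2M}\chi_l^*\chi_{l'}.
\]
On sector $0$ this equals $-(q^{-1}\Sigma+q\Sigma^*)$, where $\Sigma=\sum_{0\leq l<l'<2M}\chi_l^*\chi_{l'}$. By \eqref{eq:para}, it is
\[
\frac{4M-\delta^{-2/N}(Q^*Q+QQ^*)}{2\cos(\pi/N)}\,.
\]
So $\Omega$ is an eigenvector of $Q^*Q+QQ^*$. Charge conjugation gives $\|Q^*\Omega\|=\|Q\Omega\|$, and hence
\begin{equation}\label{eq:slope}
1+Y_1=\frac{\tau_2(qt)\tau_2(t/q)}{(1+t)^{2M}}=4-4\delta^{-2/N}\|Q\Omega\|^2\,t+O(t^2).
\end{equation}

\subsection{A differential equation}

Consider the equation
\[
\varphi''(x)=(e^x-\vep)^N\varphi(x),
\]
which appears in the study of integrable boundary interactions in \cite{LVZ,Luk}. We use only standard Liouville--Green asymptotics \cite{Olver}. There is a non-zero solution $\varphi(x,\vep)$, entire in $\vep$, which decays as $x\to+\infty$. For $k\in\frac12\Z$, the function $\varphi_k=\varphi(x-2\pi ik/N,q^{-2k}\vep)$ solves the equation with the right-hand side multiplied by $(-1)^{2k}$.

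For $k-l\in\Z$ let $[k,l]$ be the Wronskian of $\varphi_k$ and $\varphi_l$. Then $[k,k+1]$ never vanishes, and $\vep\mapsto\vep/q$ raises both indices by $\frac12$. Put $\gamma=\vep^{N/2}$, $n=(N-1)/2$ and
\[
y_j=\frac{[-\frac j2,\frac j2]\,[-\frac j2-1,\frac j2+1]}{[-\frac j2-1,-\frac j2]\,[\frac j2,\frac j2+1]}\,,\qquad y_\pm=e^{\pm2\pi\gamma}\frac{[-n,n]}{[n,n+1]}\,.
\]
The shift $x\mapsto x-2\pi i$ sends $\varphi_k$ to $\varphi_{k+N}$. For $k\in n+\Z$ its eigenvalues are $e^{\pm2\pi\gamma}$, as one sees at $x\to-\infty$. Taking its trace gives
\[
[-n-1,n+1]=[-n,n]+2\cosh(2\pi\gamma)\,[n,n+1],
\]
that is, $1+y_{N-1}=(1+y_+)(1+y_-)$. The Pl\"ucker identity now shows that $y_1,\dots,y_{N-2},y_\pm$ satisfy the first relation in \eqref{eq:Y}, with $\vep$ in place of $t$.

\begin{lemma}\label{lem:ode}
The functions $y_1,\dots,y_{N-2},y_+$ are bounded for $\Re\gamma\geq0$. At $\vep=0$ we have $y_+=N-1$, and
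\[
1+y_1=4-4A_NB_N\,\vep+O(\vep^2).
\]
\end{lemma}

\begin{proof}
For the bound we may assume $|\gamma|\geq1$. A shift of $x$ by $\log\vep$ turns the equation for $\varphi_k$ into $\varphi''=(-1)^{2k}\gamma^2(e^x-1)^N\varphi$. Let $\xi(x)=\int_0^x(e^{x'}-1)^{N/2}dx'$. This Schwarz--Christoffel map sends the strip $0<\Im x<\pi$ onto the region bounded by the rays $\arg\xi=0$ and $\arg\xi=(N/2+1)\pi$ and the line $e^{i\pi N/2}(\mathbb R+i\pi)$. With the mirror image, it covers the sector $|\arg\xi|\leq N\pi/2$. For $|k|\leq N/2$, the ray $\arg\xi=\pi k$ ends at $x=+\infty+2\pi ik/N$.

In this sector, $\Phi=\sqrt{\xi'}\,\varphi$ satisfies $\partial_\xi^2\Phi=((-1)^{2k}\gamma^2+O(\xi^{-2}))\Phi$. Let $\hat\varphi_k$ be the multiple of $\varphi_k$ with $\Phi\sim\exp(-\gamma e^{-i\pi k}\xi)$. The Volterra equation along the ray shows that $\Phi$ and $\gamma^{-1}\partial_\xi\Phi$ are bounded at $|\xi|=1/|\gamma|$, uniformly for $\Re\gamma\geq0$. Gr\"onwall's inequality carries this bound along the circle $|\xi|=1/|\gamma|$. So the Wronskians of the $\hat\varphi_k$ with $|k|\leq N/2$ are $O(\gamma)$, while adjacent Wronskians have modulus exactly $2|\gamma|$. This bounds $y_1,\dots,y_{N-2}$. Also $\xi(x+2\pi i)=(-1)^N\xi(x)+2\pi e^{i\pi(n+1)}$ for $\Re x>0$. Hence $\hat\varphi_{-n}(x-2\pi i)$ equals $e^{2\pi\gamma}\hat\varphi_{n+1}(x)$ up to a phase, which bounds $y_+$.

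The first variation of $\varphi'/\varphi$ under a change $\dot V$ of the potential is $-\varphi^{-2}\int_x^\infty\dot V\varphi^2$. So, to first order in $\vep$, we may replace the potential by $e^{Nx}-N\vep e^{(N-1)x}$. Then $\varphi$ is asymptotically proportional to $x-p_0-p_1\vep$ as $x\to-\infty$. At $\vep=0$ it is the Bessel function $K_0(\frac2Ne^{Nx/2})$, with asymptotic slope $-N/2$. This gives $y_+=N-1$ at $\vep=0$, and
\[
p_1=\frac4N\int_{\mathbb R}e^{(N-1)x}K_0\big(\tfrac2Ne^{Nx/2}\big)^2dx=N^{2s-2}\frac{\Gamma(s)^4}{\Gamma(2s)}\,.
\]
With $x_k=2\pi ik/N+q^{-2k}p_1\vep$, we find to first order
\[
1+y_1=\frac{(x_{1/2}-x_{-3/2})(x_{3/2}-x_{-1/2})}{(x_{-1/2}-x_{-3/2})(x_{3/2}-x_{1/2})}=4\Big(1-\frac{2N}\pi\sin^3\frac\pi N\;p_1\vep\Big).
\]
Since $\Gamma(s)\sin(\pi/N)=\pi/\Gamma(1/N)$, the last coefficient is $A_NB_N$.
\end{proof}

\subsection{Comparison}

Fix $\beta>1$. For $\zeta>0$ and $a\neq-$, let $f_a(\zeta)$ be the value of $|y_a|$ at $\gamma=\beta\zeta/\delta$, and put $f_-=\vartheta^{2M}f_+$. We claim that for large $M$
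\begin{equation}\label{eq:sub}
\log f_a\leq\sum_{b\sim a}\mathcal K\log(1+f_b)\qquad(a\neq-).
\end{equation}
Since $\log|y_a|$ is subharmonic and bounded above, this holds with $|y_-|=e^{-4\beta M\zeta}f_+$ in place of $f_-$. The difference $\log(1+f_-)-\log(1+|y_-|)$ is non-negative on an interval $(0,\zeta_0]$ depending only on $\beta$, and its integral there is at least $c_\beta\delta$. Its negative part on $(\zeta_0,\infty)$ has exponentially small integral. The kernel of $\mathcal K$ decreases in $x$, so the difference has non-negative image under $\mathcal K$. This proves \eqref{eq:sub}.

We finish with a contraction argument of the kind used in \cite{HR}. For $a\neq-$ let $d_a=\sup_\zeta\max(0,\log f_a-\log Y_a)<\infty$, and put $d_-=d_+$. As $\mathcal K1=\frac12$, relations \eqref{eq:TBA} and \eqref{eq:sub} give $d_a\leq\frac12\sum_{b\sim a}d_b$ for all nodes. The adjacency matrix of $D_N$ has norm less than $2$, so all $d_a=0$.

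Thus $Y_1\geq|y_1|$ at $\vep=(\beta/\delta)^{2/N}t$, for all $t>0$. Comparing \eqref{eq:slope} with Lemma~\ref{lem:ode} as $t\to0$ gives $\|Q\Omega\|^2\leq\beta^{2/N}A_NB_N$ for large $M$. Letting $\beta\to1$ completes the proof of Proposition~\ref{prop:gs}.

\section{The Scaling Limit}\label{sec:limit}

We take all limits $M\to\infty$ along a fixed free ultrafilter. The answer will not depend on it, which implies ordinary convergence.

\subsection{Holomorphic fields}

We now know that $-C\delta\leq E_0\leq0$. Let $\cE\geq0$ be the operator with eigenvalues $(E_a-E_0)/\delta$, and write $S=e^{-2i\delta\cP}$ with the principal logarithm. Put $\hat\psi=\delta^{-s}\psi_0/2$. On each window $\Pi_{h\delta}$, Lemma~\ref{lem:eig} and Proposition~\ref{prop:CR} show that $\cP$ and $\hat\psi$ are bounded, and that
\begin{equation}\label{eq:exp}
\frac{T(\theta)}{\Lambda_0(\theta)}=1-\delta\big(\cE\sin\theta+i(1-\cos\theta)\cP\big)+O(\delta^2),\qquad\delta^{-s}\psi^+(e)=S^j\hat\psi S^{-j}+O(\delta^{1/N}).
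\end{equation}
Insert these expansions into \eqref{eq:CR2}, where $X_1=SX_0S^{-1}$. We get
\[
[\cE\sin\theta+i(1-\cos\theta)\cP,\hat\psi]=-i(e^{i\theta}-1)[\cP,\hat\psi]+O(\delta^{1/N}),
\]
that is,
\begin{equation}\label{eq:holo}
[\cE-\cP,\hat\psi]=O(\delta^{1/N}).
\end{equation}

For every $E\geq h_0\delta$ we have $\|\Pi_E\psi^\pm(e)\Pi_E\|\leq CE^s$, the case $E>E_*$ being trivial. Decomposing over dyadic $E$ gives
\begin{equation}\label{eq:ebound}
\|e^{-y\cE}\,\delta^{-s}\psi^\pm(e)\,e^{-y\cE}\|\leq Cy^{-s}\qquad(0<y\leq1).
\end{equation}
It also shows that, for fixed $y$, compressing by $\Pi_{h\delta}$ makes an error which tends to zero as $h\to\infty$, uniformly in $M$.

Consider bounded sequences of vectors lying in some window $\Pi_{h\delta}$, with the limiting inner product, modulo null sequences. Let $\cV_{k,h}$ be the Hilbert space of those vectors in sector $k$ on which $\cE=\cP=h$. Here $h\geq0$ and $h\in-k^2/N+\Z$. Put $\cV_k=\bigoplus_h\cV_{k,h}$ (algebraic sum), so that $\Omega\in\cV_{0,0}$. By \eqref{eq:holo}, the limit of $\hat\psi$ preserves $\ker(\cE-\cP)$. On $\cV_{k,h}$ it therefore has only the bounded components $\Psi^+_r:\cV_{k,h}\to\cV_{k+1,h-r}$. Set
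\[
\Psi^-_r=(\Psi^+_{-r})^*,\qquad\psi^\pm(z)=\sum_r\Psi_r^\pm e^{irz}.
\]
By \eqref{eq:exp} and \eqref{eq:ebound}, the left-hand side in the Theorem tends to the holomorphic function
\begin{equation}\label{eq:G}
G_\ep(z)=\aver{\Omega,\psi^{\ep_1}(z_1)\cdots\psi^{\ep_p}(z_p)\Omega},\qquad|G_\ep(z)|\leq C\prod_i\min\big(1,\min_{j\neq i}|\Im(z_i-z_j)|\big)^{-s}.
\end{equation}
For bounded $\Im z_i$, the same bound holds between any two vectors $v,v'$ of $\bigoplus\cV_k$.

Between such vectors, $Q_I^\pm$ tends to $\int_I\psi^\pm(x)dx$. Lemma~\ref{lem:mom} allows us to insert $e^{-y\cE}$ between two charges and to let $y\to0$ after $M\to\infty$. Thus
\begin{equation}\label{eq:QQ}
\lim_M\aver{v',Q_I^\ep Q_{I'}^{\ep'}v}=\lim_{y\downarrow0}\int_I\int_{I'}\aver{v',\psi^\ep(x+iy)\psi^{\ep'}(x')v}\,dx'dx,
\end{equation}
uniformly in $I,I'$. Together with \eqref{eq:para}, this gives the identity of distributions
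\begin{equation}\label{eq:exch}
\psi^\ep(x+i0)\psi^{\ep'}(x')=\w^{\ep\ep'}\psi^{\ep'}(x'+i0)\psi^\ep(x)\qquad(x'<x<x'+2\pi).
\end{equation}

\subsection{Currents}

Following \cite{ZF85}, we adjoin a free boson. Let $[J^0_m,J^0_n]=2Nm\delta_{m+n,0}$, and let $\mathcal F_k$ be the Fock space generated by a unit vector $|k\rangle$ with $J_0^0=2k$. Let $\mathsf e|k\rangle=|k+1\rangle$, and
\[
V_\pm(Z)=\mathsf e^{\pm1}Z^{\pm J^0_0/N}\exp\Big(\pm\sum_{n>0}\frac{J^0_{-n}Z^n}{nN}\Big)\exp\Big(\mp\sum_{n>0}\frac{J^0_nZ^{-n}}{nN}\Big).
\]
Then $V_\ep(Z)V_{\ep'}(W)=(Z-W)^{2\ep\ep'/N}:\!V_\ep(Z)V_{\ep'}(W)\!:$. On $\bigoplus_{k\in\Z}\cV_{k\bmod N}\otimes\mathcal F_k$ we define, with $Z=e^{-iz}$,
\[
\cJ^\pm(Z)=Z^{-s}\psi^\pm(z)\otimes V_\pm(Z)=\sum_{n\in\Z}\cJ_n^\pm Z^{-n-1},\qquad L_0=h+\frac{k^2}N+(\text{Fock level}).
\]
The mode $\cJ_n^\pm$ lowers $L_0$ by $n$ and is bounded on each eigenspace of $L_0$. We have $(\cJ_n^+)^*=\cJ^-_{-n}$ and $[J^0_m,\cJ^\pm_n]=\pm2\cJ^\pm_{m+n}$. We write $\Omega$ for $\Omega\otimes|0\rangle$. Since $L_0\geq k^2/N$,
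\begin{equation}\label{eq:vac}
\cJ^\pm_n\Omega=0\quad(n\geq0),\qquad(\cJ^+_{-1})^{N+1}\Omega=0.
\end{equation}
Let $\cU$ be the space generated from $\Omega$ by the modes of $\cJ^\pm$ and $J^0$.

\begin{prop}\label{prop:cur}
There are a constant $0\leq A\leq A_N$ and operators $K_n$ on $\cU$ such that
\begin{equation}\label{eq:comm}
[\cJ^\pm_m,\cJ^\pm_n]=0,\qquad[\cJ^+_m,\cJ^-_n]=K_{m+n}+Am\,\delta_{m+n,0}.
\end{equation}
There are also operators $L_{\pm1}$ on $\cU$ with $L_{\pm1}\Omega=0$, $L_1^*=L_{-1}$ and $[L_m,J_n]=-nJ_{m+n}$ for $J=\cJ^\pm,J^0$.
\end{prop}

\begin{proof}
\emph{Locality.} The phase in \eqref{eq:exch} is cancelled by that of $(Z-W)^{2\ep\ep'/N}$. So the matrix elements of $\cJ^\ep(Z)\cJ^{\ep'}(W)$ and $\cJ^{\ep'}(W)\cJ^\ep(Z)$ continue one another analytically across $|Z|=|W|$, away from $Z=W$. Near $Z=W$ they are bounded by
\[
C\,|Z-W|^{2\ep\ep'/N}\,\big||Z|-|W|\big|^{-2s},
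\]
by \eqref{eq:G}. The mean value inequality for the logarithm of the modulus, on discs of radius $|Z-W|/2$, improves this to $C|Z-W|^{2\ep\ep'/N-2s}$. For $\ep\neq\ep'$ the pole has order at most $2$. For $\ep=\ep'$ its order is less than $2$, and is even by symmetry, so there is no pole.

By the standard consequence of locality \cite{Kac} and \eqref{eq:vac}, the function $\mathcal R(Z)=\aver{\Omega,\cJ^{\ep_1}(Z_1)\cdots\cJ^{\ep_p}(Z_p)\Omega}$, with $\sum\ep_i=0$, is a polynomial divided by $\prod_{i<j}(Z_i-Z_j)^2$. It is homogeneous of degree $-p$ and independent of the order of the fields.

\emph{M\"obius covariance.} Take distinct real $Z_i$ and $a\to+\infty$. Since $\sum_{i<j}2\ep_i\ep_j=-p$, the bound \eqref{eq:G} gives
\[
|\mathcal R(Z+a)|=a^{-p}|\mathcal R(1+Z/a)|\leq Ca^{-p}\,a^{ps}\,a^{p/N}=C.
\]
The function $\mathcal R(Z+a)$ is a polynomial in $a$, so it is constant. The Ward identities of $J^0$ extend this translation invariance to correlation functions containing $J^0$. Thus the vacuum expectation vanishes on the image of the derivation $J_n\mapsto-nJ_{n-1}$. Taking adjoints, the same holds for $J_n\mapsto-nJ_{n+1}$. These two derivations therefore define the required operators $L_{\mp1}$ on $\cU$.

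\emph{The double pole.} Let $\cC(W)=\sum\cC_nW^{-n}$ be the value of $(Z-W)^2\cJ^+(Z)\cJ^-(W)$ at $Z=W$. It commutes with $J^0$. A vacuum correlation function of $\cC(W)$ with fields $\cJ^\pm(Z_i)$ is rational in $W$, and regular at $0$ and $\infty$. Let the $|Z_i|$ be distinct, and let $Z\to W$ and then $W\to Z_i$ radially. By \eqref{eq:G} the function is $O(|W-Z_i|^{-s})$. As $s<1$ it has no poles, so it is constant. Letting $W\to0$, we see that $\cC(W)=A$ on $\cU$, provided that $\cC_0\Omega=A\Omega$.

We have $\cC_0\Omega\in\cV_{0,0}$. For $v\in\cV_{0,0}$, homogeneity gives
\[
\aver{v,\psi^\pm(z)\psi^\mp(z')\Omega}=\aver{v,\cC_0\Omega}\,d(z-z')^{-2s},\qquad d(z)^{-2s}=\sum_{n\geq0}\frac{(2s)_n}{n!}e^{i(n+s)z}.
\]
By \eqref{eq:QQ}, both $\aver{v,Q^*Q\Omega}$ and $\aver{v,QQ^*\Omega}$ tend to $\aver{v,\cC_0\Omega}$ times
\[
4\sin^2(\pi s)\sum_{n\geq0}\frac{(2s)_n}{n!\,(n+s)^2}=-4\sin^2(\pi s)\,\partial_a\frac{\Gamma(a)\Gamma(1-2s)}{\Gamma(a+1-2s)}\Big|_{a=s}=B_N.
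\]
Proposition~\ref{prop:gs} now shows that $\cC_0\Omega=A\Omega$ with $0\leq A\leq A_N$. This proves \eqref{eq:comm}.
\end{proof}

\subsection{The $N$-point function}

By \eqref{eq:comm}, \eqref{eq:vac} and the $L_0$ grading,
\[
G_{+\dots+}(z_1,\dots,z_N)=c_N\prod_{i<j}d(z_i-z_j)^{-2/N},\qquad c_N=\big\langle\Omega\otimes|N\rangle,(\cJ^+_{-1})^N\Omega\big\rangle.
\]

\begin{lemma}\label{lem:cN}
We have $c_N=(N-1)!/\Gamma(1/N)^N=N!\,(A_N/N)^{N/2}$.
\end{lemma}

\begin{proof}
By \eqref{eq:para} and the $\w$-binomial theorem, $(Q_I^+)^N=\delta\sum_l\chi_l^N$, which is a scalar tending to $|I|$. Take its expectation in $\Omega$, and insert factors $e^{-y_i\cE}$ between consecutive charges. By Lemma~\ref{lem:mom}, $Q_I^-e^{-y\cE}$ is bounded uniformly in $M$ for $y>0$, and $\lim_{y\to0}\lim_M\|(1-e^{-y\cE})(Q_I^+)^k\Omega\|=0$. So the insertions may be removed after $M\to\infty$, starting from the right. Hence $|I|/c_N$ is the limit of the integral of $\prod_{i<j}d(z_i-z_j)^{-2/N}$ over $N$ vertical translates of $I$, as their heights tend to zero.

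Deform the $i$-th segment, with fixed endpoints, by adding the height $(N-i)\operatorname{dist}(x,\partial I)$. For small $|I|$ the integrand is then bounded by $C\prod_i\operatorname{dist}(x_i,\partial I)^{-s}$, so we can pass to the limit. Rescaling and letting $|I|\to0$ gives $c_N\mathcal S(-1/N)=1$, where
\[
\mathcal S(g)=\int\prod_{i<j}\big(-i(z_i-z_j)\big)^{2g}\,dz_1\cdots dz_N
\]
is taken over the deformed paths from $0$ to $1$. This is analytic for $\Re g>-1/(N-1)$. For $g>0$ we flatten the paths, sum over the orderings of the points, and apply Selberg's formula \cite{AAR}:
\[
\mathcal S(g)=\frac1{N!}\prod_{j=1}^N\frac{\sin\pi jg}{\sin\pi g}\cdot\frac{\Gamma(1+jg)\,\Gamma(1+(j-1)g)^2}{\Gamma(1+g)\,\Gamma(2+(N+j-2)g)}\,.
\]
At $g=-1/N$ use $\sin(\pi x)\Gamma(1-x)=\pi/\Gamma(x)$. The products telescope to $\Gamma(1/N)^N/(N-1)!$.
\end{proof}

\section{Identification with the Parafermionic CFT}\label{sec:ident}

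Relations \eqref{eq:comm} do not yet determine the limit, because $K$ might contain a second neutral current besides $J^0$. We now exclude this. Note that $A=\|\cJ^+_{-1}\Omega\|^2>0$, since $c_N\neq0$.

\subsection{A unitarity bound}

By \eqref{eq:vac}, the function
\[
P(x)=\big\|\exp(\sqrt x\,\cJ^+_{-1})\Omega\big\|^2=\sum_k\|(\cJ_{-1}^+)^k\Omega\|^2\frac{x^k}{k!^2}
\]
is a polynomial of degree at most $N$.

\begin{lemma}\label{lem:unit}
The ratio $P(x)/(1+Ax/N)^N$ is non-increasing for $x\geq0$.
\end{lemma}

\begin{proof}
For real $(\alpha,\beta)\neq(0,0)$ and $m=0,\pm1$, put
\[
B_n=\alpha(J^0_n-N\delta_{n,0})+\beta(\cJ^+_{n-1}+\cJ^-_{n+1}),\qquad\tilde L_m=L_m-\tfrac12J^0_m+\tfrac N4\delta_{m,0}.
\]
By Proposition~\ref{prop:cur}, the $\tilde L_m$ satisfy the $\mathfrak{sl}_2$ relations, and
\[
B_n^*=B_{-n},\qquad[\tilde L_m,B_n]=-nB_{m+n},\qquad[B_m,B_n]=bm\,\delta_{m+n,0},\qquad b=2N\alpha^2+2A\beta^2.
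\]
As in the coset construction \cite{GKO}, the operators $L'_m=\tilde L_m-\frac1{2b}\sum_n:\!B_{m-n}B_n\!:$ again satisfy the $\mathfrak{sl}_2$ relations, with $(L_1')^*=L'_{-1}$.

We claim that $L_0'\geq0$. We have $\tilde L_0=h+(k-N/2)^2/N+(\text{Fock level})\geq0$, and each eigenspace of $\tilde L_0$ meets finitely many eigenspaces of $L_0$. The operators $L_{\pm1}$ are bounded on these spaces, by induction from $\|L_{-1}v\|^2=2\aver{v,L_0v}+\|L_1v\|^2$. So the $L_m'$ extend to bounded operators between the completed eigenspaces of $\tilde L_0$. Argue by induction on the eigenvalue. Let $v$ lie in the negative spectral subspace of $L_0'$. Then $L_1'v$ lies in the negative spectral subspace one level down, so it vanishes. Hence $2\aver{v,L_0'v}=\|L'_{-1}v\|^2\geq0$, and $v=0$.

It follows that $\aver{B_0}^2\leq2b\aver{\tilde L_0}$ in every normalised state of $\cU$. Apply this to the state proportional to $\exp(\sqrt x\,\cJ^+_{-1})\Omega$, and write $y=P'(x)/P(x)$. Here $\tilde L_0=N/4$, $\aver{J^0_0}=2xy$ and $\aver{\cJ^+_{-1}}=\sqrt x\,y$. Thus
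\[
\big(\alpha(2xy-N)+2\beta\sqrt x\,y\big)^2\leq N(N\alpha^2+A\beta^2).
\]
Optimising over $\alpha$ and $\beta$ gives $(2xy-N)^2/N+4xy^2/A\leq N$. This is $y\leq(1/A+x/N)^{-1}$, as required.
\end{proof}

\subsection{Proof of the Theorem}

The ratio in Lemma~\ref{lem:unit} equals $1$ at $x=0$. By the Cauchy--Schwarz inequality, Lemma~\ref{lem:cN} and Proposition~\ref{prop:cur}, its limit at infinity is
\[
\frac{\|(\cJ^+_{-1})^N\Omega\|^2}{N!^2(A/N)^N}\ \geq\ \frac{c_N^2}{N!^2(A/N)^N}=\Big(\frac{A_N}A\Big)^N\ \geq\ 1.
\]
So equality holds throughout:
\begin{equation}\label{eq:equal}
A=A_N,\qquad P(x)=(1+Ax/N)^N,\qquad(\cJ^+_{-1})^N\Omega=c_N\,\Omega\otimes|N\rangle.
\end{equation}

From \eqref{eq:comm} and \eqref{eq:vac} we compute
\[
\|(\cJ^+_{-1})^2\Omega\|^2=2A^2-\|K_{-1}\Omega\|^2,\qquad\aver{J^0_{-1}\Omega,K_{-1}\Omega}=2A,\qquad\|J^0_{-1}\Omega\|^2=2N.
\]
The coefficient of $x^2$ in \eqref{eq:equal} gives $\|K_{-1}\Omega\|^2=2A^2/N$. Hence the field $K'=K-(A/N)J^0$ satisfies $K'_{-1}\Omega=0$. Since $K_n=[\cJ_0^+,\cJ_n^-]$, we have $K_n'\Omega=0$ for $n\geq0$ and $[L_{-1},K'_n]=-nK'_{n-1}$. So $K'(W)\Omega=0$. By Dong's lemma \cite{Kac}, $K'$ is local with respect to $\cJ^\pm$ and $J^0$. In any correlation function we can therefore move it next to $\Omega$, and so $K'=0$ on $\cU$.

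The currents $J^\pm=\sqrt{N/A_N}\,\cJ^\pm$ and $J^0$ thus satisfy the relations of $\widehat{\mathfrak{sl}}_2$ at level $N$. The space $\cU$ is unitary and generated by a vacuum vector, so it is the irreducible vacuum module.

It remains to identify the vectors $v_\ell$. By \eqref{eq:equal}, $v_1=\Omega\otimes|N\rangle$. The relation $\cJ^+_{n-2}\,\mathsf e^N=\mathsf e^N\cJ^+_n$ then gives $v_\ell=\Omega\otimes|\ell N\rangle$ for all $\ell\geq0$. By charge conjugation, the overlap of $(\cJ^-_{-1})^N\Omega$ with $\Omega\otimes|{-N}\rangle$ is also $c_N$, which is the norm of this vector. So the same formula holds for $\ell<0$. Removing the boson factor from $\aver{v_\ell,J^{\ep_1}(Z_1)\cdots J^{\ep_p}(Z_p)v_0}$ in \eqref{eq:ZF} now yields $G_\ep=A_N^{p/2}G_\ep^{\rm CFT}$. \qed

\section{Conclusions}\label{sec:conc}

We have shown that the discretely holomorphic parafermions of the FZ model converge, for every $N\geq3$, to the generating fields of the $\Z_N$-parafermionic CFT. The amplitude $A_N$ does not depend on the anisotropy. For the three-state Potts model it is $3^{1/3}/\Gamma(1/3)^2\approx0.2010$. Reflection of the lattice gives the corresponding statement for the antiholomorphic parafermions.

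Three properties of the quantum group currents of \cite{IW} make up for the missing Cauchy--Riemann equations. Their dependence $\zeta^{1/N}$ on the spectral parameter fixes the scaling dimension. The $N$-th power of their charge is a scalar, which fixes the $N$-point amplitude. Finally, the quadratic expression $Q^*Q+QQ^*$ belongs to the commuting family of transfer matrices, which bounds the two-point amplitude. Unitarity then leaves only one possibility for the limit.

Our result concerns parafermions of one chirality, at distinct heights on a cylinder. We have not treated the spin and energy fields, domains with boundaries, or the perturbed conservation laws found in \cite{IW} away from the FZ point. The estimates of Section~\ref{sec:low} hold in all $\Z_N$ charge sectors, so they apply equally to the sectors of the spin fields.

\end{document}
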